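# Zero-cycles with small support on complete intersections and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a very general complete intersection of large multidegree $(d_1,\dots,d_c)$ in a smooth projective variety $Y$. We describe the zero-cycles on $X$ that are supported on $O(d_1\cdots d_c)$ points and whose class comes from $Y$. They are cut out, as cycles, by subvarieties of $Y$ of bounded degree. The proof rests on a structure theorem for Cayley–Bacharach subsets of $X$. When $Y$ is a projective space, we deduce that the shortest linear relation among points in $CH_0(X)_{\mathbb Q}$ involves $2\deg X-O(1)$ points, and we classify the rational equivalences between effective cycles of degree at most $\deg X$.

## 1. Introduction

Let $Y\subset\mathbb P^M$ be a smooth complex projective variety of dimension $n+c$, with $n,c\ge1$. Let $X\subset Y$ be a smooth complete intersection of hypersurfaces of degrees $d_1\le\dots\le d_c$, and put
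$$D=d_1\cdots d_c,\qquad s=d_1+\dots+d_c .$$
For a zero-cycle $z$ on $X$ with rational coefficients, $|z|$ denotes the number of points in its support. We call $z$ *ambient* if its class lies in the image of the restriction map $CH_c(Y)_{\mathbb Q}\to CH_0(X)_{\mathbb Q}$. Every linear relation among points in $CH_0(X)_{\mathbb Q}$ is an ambient cycle. So is $X\cdot W$, for any $c$-dimensional subvariety $W\subset Y$ meeting $X$ in a finite set.

Since Mumford's theorem [Mu], holomorphic forms have been used to obstruct such relations. Voisin [V1, V2] proved that no two points of a very general complete intersection in projective space are rationally equivalent if $\sum(d_i-1)\ge 2n+2$. Refinements for pairs of points are in [CLS] and [RY]. For hypersurfaces of dimension at least two in an arbitrary $Y$, Fakhruddin [Fa] showed that any $m$ points are linearly independent once the degree exceeds a linear function of $m$.

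Applied to complete intersections, these arguments give bounds that are additive in the degrees, whereas the evident relations involve about $2D$ points. For measures of irrationality, the analogous gap was pointed out in [BDELU] and closed asymptotically in [CCZ]; see the survey [CM]. We consider the version of this problem for zero-cycles.

**Question 1.1.** How many points does a relation in $CH_0(X)_{\mathbb Q}$ require when $X$ is very general? Are all short relations cut out by subvarieties of $Y$ of low degree?

We answer the second question for every $Y$ and all large multidegrees. No assumption is made on the ratios of the $d_i$ or on the size of the coefficients.

**Theorem A.** *For every $A\ge1$ there are constants $d_0$ and $\kappa$, depending only on $Y\subset\mathbb P^M$, $c$ and $A$, with the following property. Let $X$ be very general with $d_1\ge d_0$, and let $z$ be an ambient zero-cycle with $|z|\le AD$. Then there is an equality of cycles*
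$$z=\sum_i q_i\,X\cdot W_i ,$$
*where $q_i\in\mathbb Q\setminus\{0\}$ and the $W_i\subset Y$ are distinct irreducible $c$-dimensional subvarieties meeting $X$ in finite sets. Moreover, if $e=\sum\deg W_i$, then*
$$eD-\kappa\le |z|\le eD .$$

In projective space this also answers the first question, up to an additive constant.

**Theorem B.** *There are constants $d_0$ and $\kappa$, depending only on $n$ and $c$, such that a very general complete intersection $X\subset\mathbb P^{n+c}$ with $d_1\ge d_0$ has the following properties.*

1. *Any set of fewer than $2D-\kappa$ points is linearly independent in $CH_0(X)_{\mathbb Q}$.*
2. *Any set of fewer than $D-\kappa$ points is linearly independent modulo the class of a linear section.*
3. *If $Z\ne Z'$ are rationally equivalent effective integral zero-cycles of degree $m\le D$, then $m\ge D-\kappa$ and $Z-Z'=X\cdot\Lambda-X\cdot\Lambda'$ for two $c$-planes $\Lambda,\Lambda'$.*

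Linear sections show that the terms $2D$ and $D$ are optimal.

The closest earlier result is due to Chen, Church and Zhao [CCZ], who prove that adjoint linear systems on $X\subset \mathbb P^{n+c}$ separate $(1-\varepsilon)D$ points. Combined with Voisin's method, this gives the independence of $(1-\varepsilon)D$ points. Separation alone cannot go beyond $D$ points, since it already fails for a linear section, and it does not describe the relations. Their lower bound for the degrees of curves is an essential input here.

Our main tool concerns the Cayley–Bacharach condition. A finite set $\Gamma\subset\mathbb P^M$ is $CB(k)$ if no form of degree $k$ is nonzero at exactly one point of $\Gamma$. Small sets of this kind lie on curves of low degree [LP, BCD, Ba] and on small configurations of linear spaces [LU, DS]. Our sets may have about $k^c$ points, so curves have to be replaced by $c$-folds.

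**Theorem C.** *For every $A\ge1$ there are constants $d_0$ and $e_0$, depending only on $Y\subset\mathbb P^M$, $c$ and $A$, with the following property. If $X$ is general and $d_1\ge d_0$, then every $CB(k)$ subset of $X$ with $k\ge s-A$ and at most $AD$ points lies on an algebraic subset of $Y$ of dimension at most $c$ and degree at most $e_0$.*

The proof of Theorem A has three steps. Voisin's infinitesimal method shows that the support of $z$ is Cayley–Bacharach, so Theorem C applies to it. On each $c$-dimensional component $W$ of the resulting set, we compare $z$ with $X\cdot W$ and find that the ratio of their coefficients is given by a rational function of bounded degree. This function takes values in $\mathbb Q$ at many points of $X\cap W$, and the generality of $X$ then forces it to be constant.

Section 2 contains estimates for Hilbert functions and base loci. We prove Theorem C in Section 3 and Theorem A in Section 4. Section 5 gives Theorem B and two further applications.

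## 2. Properties of finite sets of points

Let $S=\bigoplus S_u$ be the homogeneous coordinate ring of $\mathbb P^M$. Algebraic sets are reduced, and the degree of an algebraic set $V$ is the sum of the degrees of all its components. Recall that $V$ is the zero set of forms of degree $\deg V$. We write $h_V$ for its Hilbert function.

For a finite set $\Gamma$, let $B_t=B_t(\Gamma)$ be the zero set of the forms of degree $t$ vanishing on $\Gamma$. Thus $B_{t+1}\subset B_t$. A *separator* of $x\in\Gamma$ is a form that vanishes on $\Gamma\setminus\{x\}$ but not at $x$.

The first two lemmas are versions of results of Chardin [Ch] and Chardin–Philippon [CP].

**Lemma 2.1.** *Let $G_1,\dots,G_M$ be forms of degrees $t_1,\dots,t_M$ vanishing on $\Gamma$. If $x\in\Gamma$ is an isolated common zero of the $G_i$, then $x$ has a separator of degree $\sum(t_i-1)$.*

*Proof.* Work in an affine chart containing $\Gamma$ and write
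$$G_i(w)-G_i(y)=\sum_j a_{ij}(w,y)(w_j-y_j),\qquad \deg a_{ij}\le t_i-1 .$$
Put $\Delta=\det(a_{ij})$, and let $R$ be the local ring at $x$ of $\mathbb C[y]/(G_1,\dots,G_M)$.

If $w\in\Gamma\setminus\{x\}$, Cramer's rule gives $(w_j-y_j)\Delta(w,y)=0$ in $R$ for all $j$. Some $w_j-y_j$ is a unit, so $\Delta(w,y)=0$ in $R$. On the other hand, $\Delta(x,y)$ generates the socle of the Artinian complete intersection $R$ [BH, §2.3], so it is nonzero.

Choose a linear functional $\lambda$ on $R$ with $\lambda(\Delta(x,y))\neq0$. The homogenization of the polynomial $w\mapsto\lambda(\Delta(w,y))$ is the required separator. ∎

**Lemma 2.2.** *Let $V\subset\mathbb P^M$ have pure dimension $r$.*

1. *We have $h_V(u)\le\deg V\binom{u+r}{r}$.*
2. *Suppose that the components of $V$ are among the components of the zero set of a family of forms of degree at most $t$, where $t\geq 1$. Then $h_V(u)\ge\deg V\binom{u-Mt+r}{r}$ for $u\ge Mt$.*

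*Proof.* For (1) see [Ch]. We prove (2) by induction on $r$.

If $r=0$, each point of $V$ is an isolated zero of $M$ general forms of degree $t$ in the given ideal. Lemma 2.1 gives $h_V(Mt)=\deg V$.

If $r>0$, a general hyperplane section $V'$ satisfies the same hypothesis and has the same degree. We have $h_V(v)-h_V(v-1)\ge h_{V'}(v)$, and we sum over $Mt\le v\le u$. ∎

**Lemma 2.3.** *Let $V$ be irreducible, and let $G_1,\dots,G_m$ be forms of degrees $t_1\ge\dots\ge t_m$. A component $C$ of $V\cap\{G_1=\dots=G_m=0\}$ of codimension $i$ in $V$ has degree at most $t_1\cdots t_i\deg V$.*

*Proof.* For $l\le i$, the forms $G_l,\dots,G_m$ generate an ideal of height at least $i-l+1$ in $\mathcal O_{V,C}$. Hence we can choose successively, in the ideal of the $G$'s, forms of degrees $t_i,t_{i-1},\dots,t_1$ that are a system of parameters of $\mathcal O_{V,C}$. Now apply the refined Bézout theorem [Fu, §12.3]. ∎

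Next we cover a base locus by sets whose degrees are controlled by $h_\Gamma$. Arguments with several scales of degrees are standard in the polynomial method; compare [Wa].

**Proposition 2.4.** *There is a constant $\gamma=\gamma(M)$ with the following property. For every finite $\Gamma\subset\mathbb P^M$ and every $t\ge\gamma$, there are algebraic sets $N_0,\dots,N_M$, with $N_r$ empty or of pure dimension $r$, such that*
$$B_t\subset N_0\cup\dots\cup N_M,\qquad \deg N_r\le\gamma\,h_\Gamma(t)/t^r .$$

*Proof.* For $0\le r\le M+1$ put
$$t_r=(2M)^{M+1-r}\big\lfloor t/(2M)^{M+1}\big\rfloor .$$
For large $t$ these integers lie between $t/\big(2(2M)^{M+1}\big)$ and $t$.

We proceed downwards from $r=M$. At stage $r$ we have the sets $N_M,\dots,N_{r+1}$ and $M-r$ forms of degree at most $t_{r+1}$ vanishing on $\Gamma$. Call a component of their zero set *new* if it is not contained in $N_M\cup\dots\cup N_{r+1}$. The inductive hypothesis is that all new components have dimension $r$.

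Let $N_r$ be the union of the new components contained in $B_{t_r}$. If $r>0$, add a general form of degree $t_r$ vanishing on $\Gamma$. It vanishes identically on none of the remaining new components, so the hypothesis holds at stage $r-1$.

The set $B_t$ is contained in $B_{t_0}$ and in the zero set of all the chosen forms. Hence it is contained in $\bigcup N_r$. Since $N_r\subset B_{t_r}$ and $Mt_{r+1}=t_r/2$, Lemma 2.2 gives
$$h_\Gamma(t)\ge h_\Gamma(t_r)\ge h_{N_r}(t_r)\ge \deg N_r\,\frac{(t_r/2)^r}{r!}.\qquad ∎$$

## 3. Sets of points lying on subvarieties of bounded degree

From now on, constants implied by $O(\cdot)$ depend only on $Y\subset\mathbb P^M$, $c$, $A$ and any bounds assumed in the statement at hand. We always take $d_1$ larger than a constant of the same kind. In particular, $Y$ is cut out by forms of degree at most $d_1/2M$.

Let $F_j\in S_{d_j}$ be the equations of $X$, and put
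$$X_j=Y\cap\{F_1=\dots=F_j=0\},\qquad D_j=d_1\cdots d_j .$$
Thus $X_0=Y$, $D_0=1$ and $X_c=X$. In this section the $F_j$ are general.

We use the following theorem of Chen, Church and Zhao [CCZ, Theorem A]: *in a fixed projective space, every curve on a general complete intersection of hypersurfaces of sufficiently large degrees has degree at least the product of those degrees.*

**Lemma 3.1.** *Every positive-dimensional subvariety of $X_j$ has degree at least $D_j$.*

*Proof.* By taking hyperplane sections, it suffices to treat curves. Chow varieties are projective, so the tuples $(F_1,\dots,F_j)$ for which $X_j$ contains a curve of degree less than $D_j$ form a closed set.

To see that this set is proper, choose a finite linear projection $Y\to\mathbb P^{n+c}$ and let the $F_i$ be pullbacks of general forms. A curve $C\subset X_j$ then maps onto a curve of degree at most $\deg C$ on a general complete intersection of type $(d_1,\dots,d_j)$. Hence $\deg C\ge D_j$. ∎

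**Lemma 3.2.** *Let $0\le j\le c$. If $V\subset\mathbb P^M$ has dimension at most $j$ and degree $O(1)$, then $V\cap X_j$ is finite.*

*Proof.* We may assume $j\geq 1$. By Lemma 2.3, a positive-dimensional component has degree at most $d_2\cdots d_j\deg V<D_j$. This contradicts Lemma 3.1. ∎

**Lemma 3.3.** *Let $\Gamma\subset X$ be $CB(k)$ with $k\ge s-O(1)$. Fix $1\le j\le c$ and put $t=\lfloor d_j/2M\rfloor$. Then no point $x\in\Gamma$ is isolated in $B_t\cap X$ and satisfies $\dim_xB_t\le c-j$.*

*Proof.* Suppose that $x$ is such a point. We have $B_t\subset Y$, and $B_{d_i}\subset B_t\cap X_i$ for $j<i\le c$. The $c-i$ forms $F_{i+1},\dots,F_c$ cut $B_t\cap X_i$ down to a set in which $x$ is isolated. Therefore
$$\dim_xB_t\le c-j,\qquad \dim_xB_{d_i}\le c-i\quad(j<i\le c).$$

We can thus choose $M$ forms vanishing on $\Gamma$ one after another, each lowering the local dimension at $x$ by one. The first $M-c+j$ have degree $t$, and the others have degrees $d_{j+1},\dots,d_c$. By Lemma 2.1, $x$ has a separator of degree at most
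$$Mt+d_{j+1}+\dots+d_c\le s-d_j/2\le k .$$
This contradicts $CB(k)$. ∎

**Corollary 3.4.** *A nonempty $CB(k)$ subset of $X$ with $k\ge s-O(1)$ lies on no algebraic set $V$ of dimension less than $c$ and degree $O(1)$.*

*Proof.* Otherwise $B_t\subset V$ for $t=\lfloor d_1/2M\rfloor$, and $V\cap X$ is finite by Lemma 3.2. This contradicts Lemma 3.3 with $j=1$. ∎

*Proof of Theorem C.* Let $\Gamma$ be the given set. We show by descending induction on $j$ that $\Gamma$ lies on a set $V_j\subset\mathbb P^M$ of pure dimension $c-j$ and degree $O(D_j)$. Then $V_0\cap Y$ has the required properties.

For $j=c$ take $V_c=\Gamma$. Suppose that $V_j$ is given, with $j\ge1$, and put $t=\lfloor d_j/2M\rfloor$. Lemma 2.2 gives $h_\Gamma(t)=O(D_jd_j^{\,c-j})$. By Proposition 2.4, $B_t\subset\bigcup N_r$ with
$$\deg N_r=O\big(D_jd_j^{\,c-j-r}\big). \tag{3.1}$$

First, $N_r\cap X$ is finite for $r\le c-j$. This is clear for $r=0$. For $r\ge1$, Lemma 2.3 bounds the degree of a positive-dimensional component by
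$$O\Big(D_j\,d_j^{\,c-j-r}\prod_{i=c-r+2}^{c}d_i\Big)=O(D/d_{c-r+1}).$$
This is less than $D$, contrary to Lemma 3.1. It now follows from Lemma 3.3 that every point of $\Gamma$ lies on some $N_r$ with $r>c-j$.

Next, fix $r>c-j$. The set $X_{j-1}$ is cut out by forms of degree $d_j$. By (3.1) and Lemma 2.3, a component of $N_r\cap X_{j-1}$ of dimension $r'$ has degree
$$O\big(D_{j-1}\,d_j^{\,c-j+1-r'}\big).$$
So Lemma 3.1 forces $r'\le c-j+1$.

Consequently, $r-(c-j+1)$ general forms of degree $d_j$ vanishing on $X_{j-1}$ cut $N_r$ properly. The resulting set contains $\Gamma\cap N_r$, has pure dimension $c-j+1$, and has degree $O(D_{j-1})$ by (3.1). We take for $V_{j-1}$ the union of these sets over $r>c-j$. ∎

## 4. Zero-cycles cut out by subvarieties of bounded degree

Fix a countable algebraically closed field $K\subset\mathbb C$ over which $Y$ is defined. We say that $X$ is *very general* if the coefficients of $F=(F_1,\dots,F_c)$ are algebraically independent over $K$. The exceptional loci in Lemma 3.1 are defined over $K$, so Section 3 applies to such $X$.

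Put $\mathbb A=\prod_j S_{d_j}$. To evaluate forms at finitely many points, we fix homogeneous coordinates for each point.

### 4.1. Ambient cycles and the Cayley–Bacharach condition

The following proposition adapts the infinitesimal method of [V1, V2], which is also used in [Fa]. It will be important that the same weights $\theta_x$ work for all cycles at once.

**Proposition 4.1.** *There is an integer $A_0\geq 1$, depending only on $Y\subset\mathbb P^M$ and $c$, with the following property. For every finite set $\Sigma\subset X$ there are nonzero numbers $\theta_x$, $x\in\Sigma$, such that*
$$\sum_{x\in\Sigma}a_x\theta_xP(x)=0 \tag{4.1}$$
*for every ambient cycle $\sum_{x\in\Sigma}a_x\,x$ and every $P\in S_{s-A_0}$. In particular, the support of an ambient cycle is $CB(s-A_0)$.*

*Proof.* **Spreading out.** Choose a basis of the $\mathbb Q$-vector space of ambient cycles supported on $\Sigma$. The points of $\Sigma$, the corresponding cycles on $Y$ and the rational equivalences involved are all defined over a finitely generated extension of $K(F)$. We spread them out, shrink the base, and extend scalars to $\mathbb C$.

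This gives a smooth variety $U$, a smooth morphism $U\to\mathbb A$, and a point $b\in U$ over $F$. The induced family $\mathcal X\subset Y\times U$ is smooth over $U$, and its fibre over $b$ is $X$. Each $x\in\Sigma$ extends to a section $\tilde x\subset\mathcal X$. For every ambient cycle $\sum a_x\,x$, the class of $\sum a_x\tilde x$ in $CH^n(\mathcal X)_{\mathbb Q}$ is restricted from $Y\times U$.

**Vector fields.** Fix $a\ge1$ such that $T_Y(a)$ and $K_Y(a)$ are globally generated, $H^1(\mathcal O_Y(a))=0$, and $S_{a+1}\to H^0(\mathcal O_Y(a+1))$ is surjective. Put
$$E=T_{Y\times U}|_{Y\times\{b\}}=T_Y\oplus(T_bU\otimes\mathcal O_Y).$$
Let $\mathcal V\subset H^0(Y,E(a))$ consist of the sections whose restriction to $X$ is tangent to $\mathcal X$. We claim that $\mathcal V$ generates $T_{\mathcal X}|_X(a)$.

The bundle $T_{\mathcal X}|_X$ maps onto $T_Y|_X$, and the kernel is that of the evaluation map $T_bU\otimes\mathcal O_X\to\bigoplus\mathcal O_X(d_j)$. Recall that $T_bU\to\bigoplus S_{d_j}$ is surjective. On $\mathbb P^M$, the kernel of $S_d\otimes\mathcal O(1)\to\mathcal O(d+1)$ is generated by the sections $\ell G\otimes\ell'-\ell'G\otimes\ell$, with $\ell,\ell'\in S_1$ and $G\in S_{d-1}$. So sections in $\mathcal V$ generate the twisted kernel.

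By the Euler sequence and the choice of $a$, a section of $T_Y(a)$ is represented by a derivation $v$ of $S$ with coefficients in $S_{a+1}$. Since $v(F_j)\in S_{d_j}S_a$ for each $j$, this section lifts to $\mathcal V$. The claim follows.

**The pairing.** Take general $v_1,\dots,v_n\in\mathcal V$ and a general $\tau\in H^0(K_Y(a))$. At each $x\in\Sigma$ we have $\tau(x)\ne0$, and the $v_i$ give a basis of the normal space of $\tilde x$ in $\mathcal X$. Put $A_0=(n+1)a$. For $P\in S_{s-A_0}$ consider
$$\eta=v_1\wedge\dots\wedge v_n\otimes\tau P\in H^0\big(Y,\textstyle\bigwedge^nE\otimes K_Y(s)\big).$$
By adjunction, $\eta|_X$ is a section of $\bigwedge^nT_{\mathcal X}|_X\otimes K_X$.

We use the cycle class in Hodge cohomology [EZ], which is compatible with pullback. Restriction to $X$ and contraction with $\eta$ define a homomorphism
$$\phi\colon CH^n(\mathcal X)_{\mathbb Q}\to H^n(\mathcal X,\Omega^n_{\mathcal X})\to H^n(X,\Omega^n_{\mathcal X}|_X)\to H^n(X,K_X)=\mathbb C .$$
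For a class restricted from $Y\times U$, we can contract with $\eta$ on $Y$ before restricting to $X$. The result lies in $H^n(Y,K_Y(s))$, which is zero by Kodaira vanishing. Hence $\phi$ kills these classes.

Finally, let $g_1,\dots,g_n$ be local equations of $\tilde x$. The class of $\tilde x$ comes from the local cohomology class $dg_1\wedge\dots\wedge dg_n/(g_1\cdots g_n)$, and the $g_i$ restrict to local coordinates on $X$ at $x$. Taking the residue gives $\phi(\tilde x)=\theta_xP(x)$, where $\theta_x$ is a nonzero multiple of $\tau(x)\det\big(dg_i(v_l)\big)(x)$. Thus $\theta_x\neq0$, and (4.1) follows. ∎

### 4.2. Comparison of coefficients

We first bound the failure of $X\cap W$ to impose independent conditions in degrees close to $s$.

**Lemma 4.2.** *Let $W\subset Y$ be irreducible of dimension $c$ and degree $e=O(1)$, and let $\Gamma=X\cap W$. Then, for $1\le t\le d_1/2$ and $u\ge e$,*
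$$|\Gamma|-h_\Gamma(s-t)\le e\binom{t+e}{c},\qquad h_W(u)\ge e\binom{u-e+c}{c}.$$

*Proof.* The set $\Gamma$ is finite by Lemma 3.2. Choose a general linear projection $\pi\colon W\to\mathbb P^c$ and a general linear form $\ell$. By the primitive element theorem, $1,\ell,\dots,\ell^{e-1}$ are linearly independent on $W$ over the coordinate ring of $\mathbb P^c$. This gives the second inequality.

It also gives an injection $\bigoplus_{i<e}\mathcal O_{\mathbb P^c}(-i)\to\pi_*\mathcal O_W$ with torsion cokernel. Hence
$$h^c(\mathcal O_W(-t))\le\sum_{i<e}\binom{t+i-1}{c}\le e\binom{t+e}{c}. \tag{4.2}$$

Let $\mathcal K_\bullet$ be the Koszul complex of $F_1,\dots,F_c$ on $W$, twisted by $\mathcal O(s-t)$. Its homology sheaves have finite support. Its hypercohomology in degree zero is therefore $H^0(\mathcal O_{X\cap W}(s-t))$, where the intersection is taken as a scheme. By the hypercohomology spectral sequence, the cokernel of
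$$H^0(\mathcal O_W(s-t))\to H^0(\mathcal O_{X\cap W}(s-t))$$
has dimension at most $\sum_{i=1}^ch^i(\mathcal K_i)$.

For $i<c$, the sheaf $\mathcal K_i$ is a sum of sheaves $\mathcal O_W(v)$ with $v\ge d_1/2$. Subvarieties of $\mathbb P^M$ of bounded degree form a bounded family, so they have bounded regularity. Hence $h^i(\mathcal K_i)=0$ for $0<i<c$, and $S_{s-t}\to H^0(\mathcal O_W(s-t))$ is surjective.

Since $\mathcal K_c=\mathcal O_W(-t)$, and passing to the reduced set $\Gamma$ does not increase the cokernel, the first inequality follows from (4.2). ∎

**Proposition 4.3.** *Let $z=\sum a_x\,x$ be an ambient cycle supported on a set $V\subset Y$ of dimension at most $c$ and degree $O(1)$. Let $W$ be a $c$-dimensional component of $V$, and write $X\cdot W=\sum\mu_x\,x$. Then there are $q\in\mathbb Q$ and a proper closed subset $W'\subset W$ of degree $O(1)$ such that*
$$a_x=q\mu_x\quad\text{for all }x\in (X\cap W)\setminus W' .$$
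*Moreover, $W'$ contains the intersection of $W$ with the other components of $V$.*

*Proof.* Put $\Gamma=X\cap W$ and $e=\deg W$. All $\mu_x$ with $x\in\Gamma$ are positive, so $\Gamma$ is a nonempty $CB(s-A_0)$ set. Take weights $\theta_x$ as in Proposition 4.1 for $\Sigma=\Gamma\cup\operatorname{supp}z$. Choose a form $Q$ of degree $b=O(1)$ that vanishes on the other components of $V$ but not identically on $W$.

**The ratio is a rational function.** Consider the linear map
$$(S/I_W)_{u+b}\oplus(S/I_W)_u\to\mathbb C^\Gamma,\qquad (P_1,P_2)\mapsto\Big(\theta_x\big(\mu_xP_1(x)-a_xP_2(x)Q(x)\big)\Big)_{x\in\Gamma}.$$
Apply (4.1) to $X\cdot W$ and to $z$, noting that $Q$ vanishes on $\operatorname{supp}z\setminus\Gamma$. We find that every vector in the image annihilates the forms of degree $s-A_0-b-u$.

By Lemma 4.2, the image has dimension at most $e\binom{u+A_0+b+e}{c}$, while the source has dimension at least $2e\binom{u-e+c}{c}$. So the map has a nonzero kernel for some $u=O(1)$. We obtain forms $P_1,P_2$ of degree $O(1)$, not both in $I_W$, with
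$$\mu_xP_1(x)=a_xP_2(x)Q(x)\qquad(x\in\Gamma).$$

If $P_2\in I_W$,, then $\Gamma$ lies on the divisor cut on $W$ by $P_1$, contrary to Corollary 3.4. Hence $\rho=P_1/(P_2Q)$ is a rational function on $W$. Put $W'=W\cap\{P_2Q=0\}$. Then
$$\rho(x)=a_x/\mu_x\in\mathbb Q\qquad(x\in\Gamma\setminus W'). \tag{4.3}$$
The set $\Gamma\setminus W'$ is nonempty by Corollary 3.4, so it remains to show that $\rho$ is constant.

**The function is constant.** Suppose that it is not. The data $W,P_1,P_2,Q$ are defined over a field generated over $K$ by fewer than $L$ elements, for some $L=O(1)$. Let $K'\subset\mathbb C$ be the algebraic closure of the field generated over $K$ by these elements and the coefficients of $F_1,\dots,F_{c-1}$. Since $X$ is very general,
$$\operatorname{trdeg}_{K'}K'(F_c)>\dim S_{d_c}-L. \tag{4.4}$$

For $q\in\mathbb Q$, the set $W\cap\{P_1=qP_2Q\}$ has dimension $c-1$ and degree $O(1)$. By Lemma 3.2 it meets $X_{c-1}$ in a finite set, and this finite set is defined over $K'$. By (4.3), every point of $\Gamma\setminus W'$ is therefore defined over $K'$.

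There are at least $L$ such points. Otherwise $W'\cup\Gamma$ would have dimension less than $c$ and degree $O(1)$, contrary to Corollary 3.4. As $d_c\ge L-1$, these points impose $L$ independent linear conditions on $F_c$, with coefficients in $K'$. This contradicts (4.4). ∎

### 4.3. Proof of the main theorem

To count the points in the support, we show that intersections of bounded degree are almost transverse.

**Lemma 4.4.** *Let $V,W\subset Y$ have degree $O(1)$.*

1. *If $\dim V<c$, then $|X\cap V|=O(1)$.*
2. *If $W$ is irreducible of dimension $c$, then $|X\cap W|=D\deg W-O(1)$.*

*Proof.* The given set is defined over an algebraically closed field $K'$ of transcendence degree at most $L=O(1)$ over $K$. Hence $F$ lies on no $K'$-subvariety of $\mathbb A$ of codimension greater than $L$. Put $m=L+1$.

(1) Containing $m$ given distinct points imposes $mc$ conditions on $F$. Points of $V$ move in at most $m(c-1)$ parameters. So the locus where $|X\cap V|\ge m$ has codimension at least $m$, and it does not contain $F$.

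(2) Write $X\cdot W=\sum\mu_x\,x$, so that $\sum\mu_x=D\deg W$. By (1), only $O(1)$ points of $X$ are singular on $W$. At a given smooth point of $W$, a non-transverse intersection is a condition of codimension $c+1$ on the $1$-jet of $F$. The $1$-jets at $m$ distinct points are independent, so having $m$ such points has codimension at least $m$. Thus $\mu_x=1$ with $O(1)$ exceptions.

It remains to bound the individual $\mu_x$. Fix $x\in W$ and general affine coordinates $y_1,\dots,y_M$ centred at $x$. On $W$, each of $y_{c+1},\dots,y_M$ satisfies a monic equation of degree at most $e=\deg W$ over $\mathbb C[y_1,\dots,y_c]$. Put $r=L+c+1$ and $\nu=e^Mr^c$. For every nonzero polynomial $g(y)=\alpha_1y+\dots+\alpha_ry^r$ we then have
$$\operatorname{length}\ \mathcal O_{W,x}/\big(g(y_1),\dots,g(y_c)\big)\le\nu .$$

In the space of $c$-tuples $f$ of $\nu$-jets at $x$, consider the closed cone defined by
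$$\operatorname{length}\ \mathcal O_{W,x}/(f,\mathfrak m_x^{\nu+1})>\nu .$$
We have just found an $r$-dimensional linear subspace meeting this cone only at the origin. So the cone has codimension at least $r$.

The space $\mathbb A$ surjects onto the space of jets. Letting $x$ vary in $W$, we obtain a locus in $\mathbb A$ that is defined over $K'$ and has codimension at least $r-c>L$. It does not contain $F$. By Nakayama's lemma, $\mathcal O_{W,x}/(F)$ has length at most $\nu$ for every $x$. This length bounds $\mu_x$ [Fu, Proposition 7.1]. ∎

*Proof of Theorem A.* We may assume $A\ge A_0$. By Proposition 4.1 and Theorem C, the support of $z$ lies on a set $V\subset Y$ of dimension at most $c$ and degree $O(1)$. Let $W_i$ be the $c$-dimensional components of $V$. They meet $X$ in finite sets by Lemma 3.2.

Proposition 4.3 provides numbers $q_i\in\mathbb Q$ and subsets $W_i'\subset W_i$. The cycle
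$$z'=z-\sum q_i\,X\cdot W_i$$
is ambient. It is supported on the union of the $W'_i$ and the components of $V$ of dimension less than $c$. By Proposition 4.1 and Corollary 3.4, $z'=0$.

Discard the indices with $q_i=0$, and put $e=\sum\deg W_i$. The support of $z$ lies in $\bigcup(X\cap W_i)$, so $|z|\le eD$. It contains every point of $X$ that lies on exactly one $W_i$. Applying Lemma 4.4 to the $W_i$ and to their pairwise intersections gives $|z|\ge eD-O(1)$. ∎

**Remark 4.5.** Theorem A describes the short ambient cycles, but for an arbitrary $Y$ it does not decide which of them are rationally trivial. Nori's conjecture [No] predicts that $CH_c(Y)_{\mathbb Q}\to CH_0(X)_{\mathbb Q}$ is injective, and we do not prove this. When $Y$ is a projective space, injectivity follows by taking degrees. We have also not computed the constants $d_0$ and $\kappa$.

## 5. Applications

### 5.1. Complete intersections in projective space

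*Proof of Theorem B.* Apply Theorem A with $Y=\mathbb P^{n+c}$ and $A=2$. Enlarge $d_0$ so that $D>2\kappa$. A nonzero ambient cycle $z$ with $|z|\le 2D$ then has $e\in\{1,2\}$.

A relation modulo the class of a linear section is an ambient cycle, so it involves at least $D-\kappa$ points. This proves (2).

If $z$ is rationally trivial, then $\sum q_i\deg W_i=0$, so there are at least two varieties $W_i$. Hence $e=2$, and
$$z=q\,(X\cdot\Lambda-X\cdot\Lambda'),\qquad |z|\ge2D-\kappa ,$$
for distinct $c$-planes $\Lambda,\Lambda'$ and a rational number $q>0$. This proves (1).

For (3), take $z=Z-Z'$. At most $D$ points of its support lie on $\Lambda'$, so at least $D-\kappa>D/2$ points of $X\cap\Lambda$ lie outside $\Lambda'$. One of them has multiplicity one in $X\cdot\Lambda$, so $q$ is an integer. These points also give $D\geq m\ge q(D-\kappa)$. Therefore $q=1$ and $m\ge D-\kappa$. ∎

In particular, the map $\operatorname{Sym}^mX\to CH_0(X)$ is injective for $m<D-\kappa$. It is not injective for $m=D-1$, as one sees from two general $c$-planes through a point of $X$.

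### 5.2. Gonality of curves

The bound $(1-\varepsilon)D$ for the covering gonality is proved in [CCZ]. Theorem B gives a bounded error, and it applies to every curve on $X$.

**Corollary 5.1.** *Let $X$ be as in Theorem B. Every irreducible curve on $X$ has gonality at least $D-\kappa$.*

*Proof.* Suppose that the normalization of the curve has a map of degree $m\le D$ to $\mathbb P^1$. Two general fibres push forward to distinct rationally equivalent effective cycles of degree $m$. Now apply Theorem B(3). ∎

### 5.3. Intersections with subvarieties of arbitrary degree

Xu [Xu] proved that a very general plane curve of degree $d$ meets every other plane curve in at least $d-2$ distinct points. We obtain an analogue in every dimension and codimension. We also obtain a form of Fakhruddin's theorem, modulo ambient classes, with the optimal leading term.

**Corollary 5.2.** *Let $\delta$ be the least degree of a $c$-dimensional subvariety of $Y$. There are constants $d_0$ and $\kappa$, depending only on $Y\subset\mathbb P^M$ and $c$, such that the following hold for very general $X$ with $d_1\ge d_0$.*

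1. *Any set of fewer than $\delta D-\kappa$ points of $X$ is linearly independent in the cokernel of $CH_c(Y)_{\mathbb Q}\to CH_0(X)_{\mathbb Q}$.*
2. *Every $c$-dimensional subvariety $W\subset Y$, of any degree, meets $X$ in at least $\delta D-\kappa$ distinct points.*

*In both statements the term $\delta D$ is optimal.*

*Proof.* By Theorem A with $A=\delta$, every nonzero ambient cycle has at least $\delta D-\kappa$ points in its support. This is (1). For (2), we may assume that $X\cap W$ is finite, and we apply the same bound to $X\cdot W$. Intersecting $X$ with a $c$-dimensional subvariety of degree $\delta$ shows optimality. ∎
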